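\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\pp}{\mathbb{P}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\ord}{\operatorname{ord}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Smooth points with no torus chart]{Log Calabi--Yau pairs of cluster type are not covered by open subsets of tori}
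\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Enwright, Figueroa, and Moraga proved that the interior $X\setminus B$ of a log Calabi--Yau pair with a toric model is covered, away from codimension two, by open subsets of algebraic tori. We show that such open sets need not cover the smooth locus. In every dimension $n\geq 105$, we construct a pair $(X,B)$ of cluster type and a smooth point of $X\setminus B$ at which no birational map to $\pp^n$ is defined, whether or not it preserves the volume form. Thus uniform rationality fails even in the interior of a cluster type pair. We also disprove their affine boundedness conjecture in dimension at least four and show that the cluster type of Fano threefolds is unbounded.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A log Calabi--Yau pair $(X,B)$ of index one has birational complexity zero exactly when it is crepant birational to $(\pp^n,\Sigma^n)$, where $\Sigma^n$ is the toric boundary~\cite[Theorem 1.6]{MM24}. The pair is of \emph{cluster type} if some crepant birational map $(\pp^n,\Sigma^n)\dashrightarrow (X,B)$ contracts no divisor of the torus $\Gm^n$. These classes contain toric varieties and compactifications of cluster varieties~\cite{GHK15}. This article is about how much of the local geometry of the torus they retain.

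\subsection{Coverings by open subsets of tori}
The structure theorem of Enwright, Figueroa, and Moraga says that, for a pair of index one and birational complexity zero, finitely many open subsets of $\Gm^n$ cover $X\setminus B$ outside a closed subset of codimension at least two~\cite[Theorem 1.2]{EFM24}. For pairs of cluster type, one can use big open subsets of $\Gm^n$~\cite[Theorem 1.3]{EFM24}. Singular points are necessarily left out, and one may hope that they are the only obstruction. Our main theorem shows that they are not.

\begin{theorem}\label{thm:main}
For every $n\geq 105$, there are an $n$-dimensional $\qq$-factorial dlt log Calabi--Yau pair $(X,B)$ and a smooth point $p\in X\setminus B$ such that:
\begin{enumerate}
\item the pair $(X,B)$ is of cluster type, so it has index one and birational complexity zero; and
\item no birational map $X\dashrightarrow \pp^n$ is defined at $p$.
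\end{enumerate}
In particular, no Zariski neighborhood of $p$ is isomorphic to an open subset of $\Gm^n$.
\end{theorem}

The maps in (2) are not assumed to be crepant, nor to be local isomorphisms at $p$. The bound on $n$ comes from crude estimates, and we do not expect it to be optimal.

\subsection{Connections with uniform rationality}
A variety is \emph{uniformly rational} if it is covered by open subsets of affine space. Gromov asked whether all smooth rational varieties have this property~\cite[\S 3.5]{Gro89}. It is preserved by smooth blow-ups, and Bogomolov and B\"ohning verified it in several further cases~\cite{BB14}. Banecki proved that a smooth rational variety is uniformly retract rational~\cite{Ban24} and becomes uniformly rational after multiplication by $\A^2$~\cite{Ban25}. Karzhemanov proposed counterexamples among compactifications of affine space~\cite{Kar18}, although~\cite{Ban25} still lists the question as open. Our arguments are independent of these works.

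Theorem~\ref{thm:main} gives a negative answer under a strong additional hypothesis: the invariant volume form of a torus chart is regular and nonzero at the point.

\begin{corollary}\label{cor:main}
For every $n\geq 105$, there is a smooth variety $U$ that is not uniformly rational, contains a big open subset of $\Gm^n$, and on which $\dlog t_1\wedge\dots\wedge\dlog t_n$ extends to a nowhere vanishing regular form.
\end{corollary}

\subsection{Pencils of hypersurfaces}
The obstruction comes from a rational variety that is rigid in one half of its movable cone. An \emph{admissible pencil} is a smooth divisor $Y\subset\pp^1\times\pp^N$ of bidegree $(1,N)$ whose fibers over $\pp^1$ have at most isolated singularities. Let $F$ be the class of a fiber and $H$ the hyperplane class of $\pp^N$. Then $-K_Y\sim H+F$, and $|H|$ defines a birational morphism onto $\pp^N$.

\begin{theorem}\label{thm:pencil}
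Let $Y$ be an admissible pencil with $N\geq 100$. Let $\cM\subset |mH+lF|$ be a mobile linear system with $l\geq m\geq 1$. Then $K_W+\frac1m\cM_W$ is pseudo-effective on any resolution $W\to Y$ on which the strict transform $\cM_W$ is free.
\end{theorem}

Hence every birational map $Y\dashrightarrow\pp^N$ has $l<m$. The proof follows Pukhlikov's method of maximal singularities and uses Zhuang's colength estimate for multiplier ideals~\cite{Zhu20}. Maximal singularities inside fibers are then controlled by the degree of a determinant on $\pp^1$.

To prove Theorem~\ref{thm:main}, we take a five-parameter family of admissible pencils that share a toric volume form. If the family varies fast enough, then Birkar's boundedness theorems extend Theorem~\ref{thm:pencil} to its total space. We then construct a model of the total space with a special fiber over a divisor of the base, whose two components are exchanged by monodromy. This model has a smooth point $p$ that is a base point of every linear system with $l<m$, and a toric volume form with no zero or pole at $p$.

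\subsection{Boundedness and the cluster type}
Two shorter constructions settle other problems from~\cite{EFM24}. A set of varieties is \emph{affinely bounded} if each of its members contains a dense affine open subset from one fixed family of finite type. The invariant $\mathcal{C}(X,B)$ is the least number of big open subsets of tori that cover $X\setminus B$ in codimension one.

\begin{theorem}\label{thm:unbounded}
The following statements hold:
\begin{enumerate}
\item for $n\geq4$, the $n$-dimensional varieties that carry a log Calabi--Yau pair of index one and birational complexity zero are not affinely bounded; and
\item for $n\geq 3$ and $k\geq 3$, there is a cluster type pair $(X,B)$ with $X$ an $n$-dimensional klt Fano variety and $\mathcal{C}(X,B)=k$.
\end{enumerate}
\end{theorem}

Part (1) disproves~\cite[Conjecture 1.9]{EFM24} for $n\geq 4$, and part (2) answers the last question of that article in the negative.

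\section{Preliminaries}

This section fixes notation and lists the results that we use. We work over $\cc$. For a divisorial valuation $v=\ord_E$ over a smooth variety, $A(v)$ denotes its log discrepancy. We refer to~\cite[Chapter 9]{Laz04} for multiplier ideals.

A linear system $\cM$ is \emph{mobile} if it has no fixed component. For $c>0$, we say that \emph{$K+c\cM$ is pseudo-effective} if $K_W+c\cM_W$ is pseudo-effective on a smooth projective model $W$ on which $\cM_W$ is free. This does not depend on $W$.

\subsection{Toric volume forms}
We first reduce Theorem~\ref{thm:main} to a local statement.

\begin{definition}
A rational top form on an $n$-dimensional variety is \emph{toric} if it equals $\dlog t_1\wedge\dots\wedge\dlog t_n$, up to a nonzero constant, for some generators $t_1,\dots,t_n$ of the function field.
\end{definition}

A toric form has order at least $-1$ along every divisorial valuation.

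\begin{lemma}\label{lem:model}
Let $p$ be a smooth point of a variety $X_0$. Assume that a toric form $\omega$ is regular and nonzero at $p$. Then a neighborhood of $p$ is isomorphic to an open subset of $X\setminus B$, for some $\qq$-factorial dlt log Calabi--Yau pair $(X,B)$ of cluster type.
\end{lemma}

\begin{proof}
We may assume that $X_0$ is smooth and affine and that $\omega$ trivializes its canonical bundle. The functions $t_i$ identify $X_0$ birationally with $\Gm^n\subset\pp^n$. The form $\omega$ has order zero along the prime divisors of $\Gm^n$, and positive order along exceptional divisors with center on $X_0$. So the finitely many prime divisors of $\Gm^n$ that are not divisors of $X_0$ have no center on $X_0$. Thus, there is a smooth projective compactification $W$ of $X_0$ on which all prime divisors of $\Gm^n$ appear, and on which
\[
\operatorname{div}(\omega)=E-B_W
\]
has simple normal crossing support. Here $E\geq0$, the divisor $B_W$ is reduced, and they have no common component.

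Consider a divisor over $W$ with center in $E$. Since $(W,B_W)$ is lc, the form $\omega$ has non-negative order along it, so it is not a component of $\Sigma^n$. It is not a divisor of $\Gm^n$ either, as these are divisors of $W$ outside $E$. Hence the pull-back of $E$ to a common resolution is exceptional over $\pp^n$. It follows that $K_W+B_W\sim E$ has numerical dimension zero.

By~\cite{Gon11}, a $(K_W+B_W)$-MMP with scaling of an ample divisor terminates. On the resulting model $(X,B)$, the transform of $E$ is effective, nef, and of numerical dimension zero, so it vanishes. Every step is an isomorphism outside the transform of $E$. Therefore $X_0\subset X\setminus B$, no divisor of $\Gm^n$ is contracted, and $\operatorname{div}(\omega)=-B$ on $X$.
\end{proof}

\subsection{Multiplicities on hypersurfaces}
We need two cases of Pukhlikov's inequality~\cite[Proposition 5]{Puk02}; see also~\cite{dF13}.

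\begin{theorem}\label{thm:puk}
Let $F\subset\pp^N$ be a hypersurface with $N\geq 100$.
\begin{enumerate}
\item If $F$ has isolated singularities, then an effective $\qq$-divisor $D\sim_\qq H$ has multiplicity at most $1$ outside a closed subset of dimension at most one.
\item If $F$ is smooth and $D_1,D_2\in|mH|$ have no common component, then $D_1\cdot D_2$ has multiplicity at most $m^2$ outside a closed subset of dimension at most one.
\end{enumerate}
\end{theorem}

\subsection{Fano type fibrations}
The following statements are~\cite[Theorem 1.1]{Bir21}, \cite[Theorem 1.1]{Bir23}, and the case of~\cite[Theorem 1.3]{Bir24} in which the base is a curve.

\begin{theorem}[Birkar]\label{thm:birkar}
Fix a dimension and a number $\epsilon>0$.
\begin{enumerate}
\item The $\epsilon$-lc Fano varieties form a bounded family.
\item There is $\epsilon'>0$ with the following property. Let $(Z,\Delta)$ be an $\epsilon$-lc pair and $\pi\colon Z\to S$ a contraction, with $K_Z+\Delta\sim_{\qq}0$ and $-K_Z$ big over $S$. Then the generalized pair induced on $S$ by the canonical bundle formula is generalized $\epsilon'$-lc.
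\item Assume moreover that $S$ is a projective curve of bounded genus and that $K_Z+\Delta\sim_\qq\pi^*L$, with $\deg L$ bounded above. Then $Z$ together with a general fiber of $\pi$ is log bounded.
\end{enumerate}
\end{theorem}

To obtain (3) from the cited theorem, add one half of a general fiber to $\Delta$.

\section{Pencils of hypersurfaces}

In this section, we prove Theorem~\ref{thm:pencil}. Throughout, $Y$ is an admissible pencil with $N\geq100$, so $\dim Y=N$. We write $F_s$ for the fiber over $s\in\pp^1$, and $Y_C$ for the preimage of an affine neighborhood $C$ of $s$. We shrink $C$ freely, and we denote by $\varpi$ a uniformizer at $s$.

\subsection{Singularities near a fiber}
The first lemma is a relative form of Zhuang's argument~\cite[\S 3]{Zhu20}.

\begin{lemma}\label{lem:colength}
Let $\Gamma\sim_\qq aH$ be an effective $\qq$-divisor on $Y_C$ with $a\leq2$. Assume that $(Y_C,\Gamma)$ is lc at all points of $F_s$ outside a closed subset of dimension at most one. Then
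\[
v(\Gamma)\leq \tfrac{11}{10}A(v)
\]
for every divisorial valuation $v$ whose center meets $F_s$.
\end{lemma}

\begin{proof}
Suppose that the inequality fails. After scaling $\Gamma$ down slightly, it still fails, we have $a<2$, and we may replace lc by klt in the hypothesis. The multiplier ideal $\cJ(\Gamma)$ is contained in
\[
\mathfrak a:=\{f\mid v(f)>A(v)/10\}.
\]
Choose $y\in F_s$ in the center of $v$. Then $\lct_y(\mathfrak a)<10$.

Let $Y'=\{\ell=0\}\subset Y_C$ be cut out by a general hyperplane of $\pp^N$ through $y$. After shrinking $C$, it is smooth and $K_{Y'}\sim0$. By the restriction theorem, $\cJ':=\cJ(Y',\Gamma|_{Y'})$ is contained in $\mathfrak a\cO_{Y'}$. By Bertini's theorem, its zero scheme meets $F_s$ in a finite set, so we may assume that this scheme is finite over $C$. Nadel vanishing gives $H^1(Y',\cJ'(2H))=0$. Hence the quadrics of $\pp^{N-1}$ generate $\cO_{Y'}/\cJ'$ over $\cO_C$. The ideal $\mathfrak b:=\mathfrak a+(\ell,\varpi)\subset\cO_{Y,y}$ therefore satisfies
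\begin{equation}\label{eq:length}
\dim\cO_{Y,y}/\mathfrak b\leq\binom{N+1}{2}.
\end{equation}

On the other hand, $\lct_y(\mathfrak b)<12$ by subadditivity~\cite[Theorem 2.9]{DK01}. Degenerate $\mathfrak b$ to a monomial ideal of the same colength. This does not increase the threshold. By~\cite{How01}, there are non-negative weights on the $N$ variables, with sum $1$, for which every monomial in this ideal has weight greater than $1/12$. At least $N/2$ variables have weight at most $2/N$. A product of three of them has weight at most $6/N<1/12$. So the colength is at least $\binom{\lceil N/2\rceil}{3}$. This contradicts~\eqref{eq:length} for $N\geq 100$.
\end{proof}

\begin{lemma}\label{lem:vertical}
Let $D\sim_\qq H$ be an effective $\qq$-divisor on $Y_C$ whose support does not contain $F_s$. Let $v$ be a divisorial valuation with center in $F_s$. Then
\[
v(D)+v(F_s)\leq\tfrac{11}{10}A(v).
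\]
If $v(D)+v(F_s)>A(v)$, then $A(v)\geq N-1$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:puk}.(1), outside a closed subset $Z$ of dimension at most one, $F_s$ is smooth and $(F_s,D|_{F_s})$ is lc. By inversion of adjunction, $(Y_C,D+F_s)$ is lc along $F_s\setminus Z$. The first claim follows from Lemma~\ref{lem:colength}. In the second, the center of $v$ lies in $Z$, so it has codimension at least $N-1$.
\end{proof}

\begin{lemma}\label{lem:horizontal}
Let $D_1,D_2$ be general members of a mobile system $\cM\subset|mH+lF|$ with $m\geq1$, and set $\Delta=\frac1{2m}(D_1+D_2)$. Then:
\begin{enumerate}
\item the pair $(Y,\frac74\Delta)$ is klt along a general fiber; and
\item $v(\Delta)\leq A(v)-1$ for every exceptional divisor $v$ whose center dominates $\pp^1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F_s$ be a general fiber. Consider a point at which the self-intersection of $\cM|_{F_s}$ has multiplicity at most $m^2$. On a general surface section through this point, the base ideal has log canonical threshold at least $2/m$ by~\cite[Theorem 0.1]{dFEM04}. By inversion of adjunction, $(Y,2\Delta)$ is lc at the point. By Theorem~\ref{thm:puk}.(2), this applies to all points of $F_s$ outside a subset of dimension at most one.

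Lemma~\ref{lem:colength} now gives $v(\Delta)\leq\frac{11}{20}A(v)$ whenever the center of $v$ meets $F_s$. This proves (1), and it proves (2) when $A(v)\geq3$. If $A(v)=2$, then the center has codimension two. So it contains a point at which $(Y,2\Delta)$ is lc, and $v(\Delta)\leq1$.
\end{proof}

\subsection{Pseudo-effectivity of the adjoint divisor}
It remains to bound the total contribution of the maximal singularities that lie in fibers.

\begin{proof}[Proof of Theorem~\ref{thm:pencil}]
Let $r\colon W\to Y$ be a log resolution of $\cM$, let $\Delta$ be as in Lemma~\ref{lem:horizontal}, and set $\lambda=l/m\geq1$. Then
\[
K_W+\tfrac1m\cM_W\sim_\qq(\lambda-1)r^*F+\sum_E\bigl(A(\ord_E)-1-\ord_E(\Delta)\bigr)E,
\]
where $E$ runs over the exceptional divisors. The horizontal coefficients are non-negative by Lemma~\ref{lem:horizontal}.(2). For $s\in\pp^1$, let $g_s\geq0$ be the least number such that adding $g_sr^*F_s$ makes the coefficients over $s$ non-negative. Set $g=\sum_s g_s$. It suffices to prove that $g\leq\lambda-1$.

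Assume that $g>\lambda-1$. In particular, some $g_s$ is positive. Define
\[
\Theta=\tfrac74\Bigl(\Delta-\sum_sg_sF_s\Bigr).
\]
Its multiplier ideal $\cJ$ is a fractional ideal, with poles only along the fibers for which $g_s>0$. The class
\[
(H+F)-K_Y-\Theta\sim_\qq\tfrac14H+\bigl(2-\tfrac74(\lambda-g)\bigr)F
\]
is ample, so $H^1(Y,\cJ(H+F))=0$. By Lemma~\ref{lem:horizontal}.(1), $\cJ$ is trivial near a general fiber $F$. Thus, there are sections
\[
\sigma_0,\dots,\sigma_N\in H^0(Y,\cJ(H+2F))
\]
that restrict to a basis of $H^0(F,H)$. Each $\sigma_i$ is a linear form whose coefficients are rational sections of $\cO_{\pp^1}(2)$. The determinant of these coefficients is a nonzero rational section of $\cO_{\pp^1}(2N+2)$, regular wherever $g_s=0$. We will show that it vanishes to order greater than $2N+2$ at each $s$ with $g_s>0$. This is a contradiction.

Fix such an $s$. There is a valuation $v$ centered in $F_s$ with
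\[
v(\Delta)-g_sv(F_s)=A-1,\qquad A:=A(v).
\]
Then $v(\Delta)+v(F_s)>A$. Lemma~\ref{lem:vertical} gives $A\geq99$ and
\begin{equation}\label{eq:fiber}
v(F_s)<\tfrac1{10}A+1\leq\tfrac19A.
\end{equation}
Let $R=\cO_{\pp^1,s}$, and let $\Lambda$ be the $R$-module spanned by the $\sigma_i$. By the definition of $\cJ$, every $\sigma\in\Lambda$ satisfies
\begin{equation}\label{eq:sigma}
v(\sigma)>v(\Theta)-A=\tfrac34A-\tfrac74\geq\tfrac7{10}A.
\end{equation}
Choose a basis $\ell_0,\dots,\ell_N$ of the linear forms over $R$ such that the $\varpi^{k_i}\ell_i$ form a basis of $\Lambda$, for some integers $k_i$. The order of the determinant at $s$ is $\sum k_i$.

Let $y$ be a point of the center of $v$. We may assume that $\ell_0(y)\neq0$, so $v(\ell_0)=0$. The differentials of $\varpi,\ell_1/\ell_0,\dots,\ell_N/\ell_0$ span the cotangent space of $Y$ at $y$. So $N-1$ of the ratios $\ell_i/\ell_0$ have independent differentials, and the sum of their values is at most $A$. The remaining ratio has value at most $\frac{11}{10}A$ by Lemma~\ref{lem:vertical}. Summing~\eqref{eq:sigma} over the basis of $\Lambda$, we get
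\[
v(F_s)\sum_ik_i>\tfrac7{10}(N+1)A-\tfrac{21}{10}A\geq\tfrac12(N+1)A.
\]
By~\eqref{eq:fiber}, we conclude that $\sum k_i>4(N+1)$.
\end{proof}

\section{Families of pencils}

In this section, we construct admissible pencils that share a toric volume form. Then we extend Theorem~\ref{thm:pencil} to families of them. We fix $N\geq100$, coordinates $(u:v)$ on $\pp^1$, and coordinates $(x_0:\dots:x_N)$ on $\pp^N$. From now on, $v$ denotes this coordinate. We write $\Omega$ for the Euler form of $\pp^N$ and $\cQ$ for the space of forms of degree $N-1$.

\subsection{Pencils with a fixed boundary}
Given forms $G_0,G_1$ of degree $N$ and $Q\in\cQ$, define
\[
b=x_0G_0+x_1G_1,\qquad Y_Q=\{uG_0+vG_1+(ux_1-vx_0)Q=0\}\subset\pp^1\times\pp^N.
\]

\begin{lemma}\label{lem:boundary}
We can choose $G_0$ and $G_1$ so that:
\begin{enumerate}
\item the form $\Omega/b$ is toric;
\item every $Y_Q$ is integral and maps birationally onto $\pp^N$; and
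\item for general $Q$, the pencil $Y_Q$ is admissible.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $f_1=w_0w_1$. For $2\leq k\leq N-1$, set $f_k=w_kf_{k-1}+g_k$, where $g_k$ is a general form of degree $k+1$ in $w_0,\dots,w_{k-1}$. By induction, $\{f_k=0\}\subset\pp^k$ is integral and singular only at $(0:\dots:0:1)$. Indeed, $\{g_k=0\}$ avoids the singular points of $\{f_{k-1}=0\}$ and meets it transversally. Let $x_1,\dots,x_N$ be general linear coordinates in $w_0,\dots,w_{N-1}$. Take $G_0=f_{N-1}$, and let $G_1$ be a general form of degree $N$ in $x_1,\dots,x_N$.

On the chart $w_0=1$, the functions $f_1,\dots,f_{N-1},b$ generate the function field of $\pp^N$, and
\[
\dlog f_1\wedge\dots\wedge\dlog f_{N-1}\wedge\dlog b=\frac{dw_1\wedge\dots\wedge dw_{N-1}\wedge dx_0}{b}.
\]
This proves (1). The form $b$ is irreducible, since it is linear in $x_0$ with coprime coefficients. As $b=x_0(G_0+x_1Q)+x_1(G_1-x_0Q)$, the coefficients of $u$ and $v$ in the equation of $Y_Q$ are coprime. This proves (2).

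For (3), let $D_s$ be the section of the fiber over $s=(u:v)$ by the hyperplane $ux_1=vx_0$. It does not depend on $Q$. For $v\neq0$, it is isomorphic to $\{uG_0+vG_1=0\}\subset\pp^{N-1}$. This pencil has a smooth base locus, so its members have finitely many singular points in total. For $v=0$, the variety $D_s$ is a cone over a smooth hypersurface. Thus $\bigcup_s\operatorname{Sing}D_s$ is finite. It contains the singular points of fibers of $Y_Q$ that lie on $\{ux_1=vx_0\}$. At each of its points, $Y_Q$ is singular for at most one value of $Q$ at that point. So a general $Y_Q$ is smooth there.

Away from $\{ux_1=vx_0\}$, a general $Y_Q$ is smooth by Bertini's theorem. There, a singular point of a fiber imposes $N+1=\dim(\pp^1\times\pp^N)$ independent conditions on $Q$. So a general $Y_Q$ has only finitely many such points.
\end{proof}

We fix these $G_0$ and $G_1$ for the rest of the article.

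\subsection{Families with large variation}
Let $V\subset\cQ$ be the subspace of forms in $x_0,x_1$. Let $T=\{t_2\neq0\}\subset\A^5$, and let $q\colon T\to V$ be a morphism that vanishes at $t^0=(0,1,0,0,0)$. Given $Q_0,\dots,Q_5\in\cQ$ and $e\geq1$, set
\begin{equation}\label{eq:Qt}
Q(t)=Q_0+q(t)+\sum_{i=1}^5t_i^eQ_i.
\end{equation}
Let $\cY\to T$ be the family of the pencils $Y_{Q(t)}$. We also regard it as a family of hypersurfaces over $T\times\pp^1$.

\begin{lemma}\label{lem:variation}
We can choose $Q_0,\dots,Q_5$ so that $Y_{Q(t)}$ is admissible for general $t$, and so that for every $d$ the following holds once $e\gg0$.

Let $Z\to\Gamma$ be a fibration onto a smooth projective curve, where $Z\subset\pp^d$ and its general fiber have degree at most $d$. Let $\Gamma\dashrightarrow T\times\pp^1$ be a map whose image contains a general point. If the general fiber of $Z\to\Gamma$ is isomorphic to the corresponding fiber of $\cY$, then $\Gamma\dashrightarrow T$ is constant.
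\end{lemma}

\begin{proof}
Let $\mathfrak M$ be the moduli space of smooth hypersurfaces of degree $N$ in $\pp^N$, which is affine. Let $j\colon\cQ\times\pp^1\dashrightarrow\mathfrak M$ send $(Q,s)$ to the class of the fiber of $Y_Q$ over $s$. If this fiber is smooth with equation $f$, consider the Kodaira--Spencer map
\[
\cQ\oplus T_s\pp^1\longrightarrow\cc[x]_N/J(f)_N,
\]
where $J(f)$ is the Jacobian ideal. Its restriction to $\cQ$ is multiplication by $ux_1-vx_0$, so the kernel of this restriction has dimension at most $(N+1)^2$.

Choose $(Q_*,s_*)$ at which the rank on $V\oplus T_s\pp^1$ is maximal. Since $\dim\cQ>(N+1)^2+N+6$, we can choose $Q_1,\dots,Q_5$ whose images are independent modulo the image of $V\oplus T_{s_*}\pp^1$. The same then holds at all nearby points. Set $P=Q_*+V+\sum_i\cc Q_i$, and let $h_i$ be the function on $P$ given by the coefficient of $Q_i$. Each $h_i$ is constant on the components of a general fiber of $j|_{P\times\pp^1}$. So there are relations
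\begin{equation}\label{eq:relation}
\sum_kj^*(a_{ik})\,h_i^k=0,\qquad a_{ik}\in\cO(\mathfrak M),
\end{equation}
whose leading coefficients do not vanish identically on $P\times\pp^1$.

Choose $Q_0\in P$ general. Then $Q(t^0)=Q_0+Q_2$ is general in $P$. We may have chosen $Q_*$ general in $\cQ$, so that $Y_{Q_*}$ is admissible. Hence, for every $e$, the pencil $Y_{Q(t)}$ is admissible for general $t$, and the leading coefficients in~\eqref{eq:relation} are nonzero at a general point of $T\times\pp^1$.

Now let $Z\to\Gamma$ be as in the statement. Its fibers define a map from $\Gamma$ to one of finitely many Chow varieties, of degree $\deg Z\leq d$. The isomorphism class of a cycle is a constructible function on these varieties. So, on each of finitely many strata, the $a_{ik}$ are given by fixed rational functions. It follows that the degrees of the $j^*(a_{ik})$ on $\Gamma$ are bounded in terms of $d$. By~\eqref{eq:relation}, so are the degrees of the $h_i$, independently of $e$. But $h_i(Q(t))$ is $t_i^e$ plus a constant. If $e$ exceeds the bound, then every $t_i$ is constant on $\Gamma$.
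\end{proof}

\begin{proposition}\label{prop:family}
Choose $Q_0,\dots,Q_5$ as in Lemma~\ref{lem:variation}. For $e\gg0$ the following holds. Let $\cM$ be any mobile linear system on $\cY$ whose restriction to a general pencil has class $mH+lF$ with $l\geq m\geq1$. Then $K+\frac1m\cM$ is pseudo-effective.
\end{proposition}

\begin{proof}
Suppose not. All bounds below depend only on $N$.

\emph{Step 1: a relative minimal model.}
Set $S=\pp^5\times\pp^1$. Let $W$ be a log resolution of $\cM$ over the closure of $\cY$ in $S\times\pp^N$. Let $E$ be the sum of the exceptional divisors that dominate $S$. Take general $D_1,D_2\in\cM_W$, and set
\[
\Delta_W=\tfrac1{2m}(D_1+D_2)+\eta E.
\]
For small rational $\eta>0$, the pair $(W,\Delta_W)$ is $\frac12$-lc and $K_W+\Delta_W$ is not pseudo-effective.

By Lemma~\ref{lem:horizontal}.(2), over a dense open subset of $S$ the smooth family $\cY$ is a good minimal model of $(W,\Delta_W)$, with relatively trivial log canonical class. By~\cite[Theorem 1.1]{HX13}, a klt pair with a good minimal model over a dense open subset of the base has one over the whole base. So we obtain a $\frac12$-lc good minimal model $(W',\Delta')$ over $S$. It has a contraction $\pi\colon W'\to S'$, with $S'\to S$ birational, such that
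\[
K_{W'}+\Delta'\sim_\qq\pi^*(K_{S'}+B_{S'}+M_{S'}).
\]
A general fiber of $\pi$ is isomorphic in codimension one to the corresponding smooth hypersurface. The latter has class group $\mathbb Z$, so they are isomorphic. In particular, $-K_{W'}$ is big over $S'$. By Theorem~\ref{thm:birkar}.(2), the generalized pair $(S',B_{S'}+M_{S'})$ is generalized $\epsilon'$-lc. Its log canonical class is not pseudo-effective.

\emph{Step 2: a bounded curve in the base.}
Take a small $\qq$-factorialization of $S'$ and run an MMP for this generalized pair. It ends with a Mori fiber space~\cite[\S 4]{BZ16}. A general fiber $\Phi$ is an $\epsilon'$-lc Fano variety, so it is bounded by Theorem~\ref{thm:birkar}.(1).

Let $\Gamma\subset\Phi$ be a general complete intersection curve for a very ample divisor of bounded degree. If $\dim\Phi=1$, take $\Gamma=\Phi$. The genus of $\Gamma$ and the degree of its normal bundle $N_\Gamma$ are bounded. The curve $\Gamma$ avoids any given closed subset of codimension two of the Mori fiber space. So we may regard it as a curve in the smooth locus of $S'$, with
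\begin{equation}\label{eq:negative}
(K_{S'}+B_{S'}+M_{S'})\cdot\Gamma<0.
\end{equation}
Let $Z=\pi^{-1}(\Gamma)$. By Bertini's theorem, $(Z,\Delta'|_Z)$ is $\frac12$-lc. By adjunction, $K_Z+\Delta'|_Z$ is the pull-back of a divisor on $\Gamma$ of degree less than $\deg N_\Gamma$. By Theorem~\ref{thm:birkar}.(3), the variety $Z$ together with a general fiber is log bounded. We choose $e$ as in Lemma~\ref{lem:variation} for this bound. Then $\Gamma$ is contracted by $S'\to\pp^5$.

\emph{Step 3: conclusion.}
Since $\Gamma$ passes through a general point, it is the fiber of $S'\to\pp^5$ over a general point $t$. Thus $Z=W'_t$, and~\eqref{eq:negative} shows that $K_{W'_t}+\Delta'|_{W'_t}$ is not pseudo-effective. However, this divisor is the push-forward of $K_{W_t}+\Delta_W|_{W_t}$, which is pseudo-effective by Theorem~\ref{thm:pencil}. This is a contradiction.
\end{proof}

\section{A smooth point with no chart}

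In this section, we choose $q$ in~\eqref{eq:Qt} and construct the birational model of $\cY$ that contains the point $p$.

\subsection{The local model}
Let $\theta\in\cc\setminus\{0,\pm1\}$ be a coordinate, and set $\kappa=\theta^{-1}-\theta$. Consider the smooth affine variety with coordinates
\[
\theta,\ y,\ a_\pm,\ z_\pm,\ \alpha_\pm,\ \beta_\pm,\ x_2,\dots,x_N,
\qquad\text{subject to}\qquad\beta_+\alpha_--\beta_-\alpha_+=\kappa.
\]
Let $\iota$ be the involution that inverts $\theta$ and exchanges the subscripts $+$ and $-$. Let $\Gm^2$ act with the weights
\[
\begin{array}{c|c|c|c|c|c}
\theta,\ y&a_\pm&z_\pm&\beta_\pm&\alpha_\pm&x_2,\dots,x_N\\ \hline
(0,0)&(0,\pm1)&(0,\pm(N-1))&(1,\mp1)&(-1,\mp1)&(-1,0)
\end{array}
\]
As $\kappa$ is a unit, the equations
\[
u+\theta^{\pm1}v=a_\pm\beta_\pm,\qquad
x_\pm:=x_0+\theta^{\pm1}x_1=a_\pm\alpha_\pm,\qquad
\zeta_\pm:=\zeta_0+\theta^{\pm1}\zeta_1=z_\pm a_\mp^{N-1}
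\]
define $\iota$-invariant regular functions $u,v,x_0,x_1,\zeta_0,\zeta_1$. Set
\[
\tau=\theta+\theta^{-1},\qquad\delta=a_+a_-,\qquad t=(\tau,\delta,\zeta_0,\zeta_1,y).
\]
The functions $u,v$ have weight $(1,0)$, all the $x_i$ have weight $(-1,0)$, and $t$ is invariant. Moreover, $ux_1-vx_0=\delta$.

We apply the previous section to
\[
q(t)=\delta^{-N}\bigl(\zeta_+x_+^{N-1}+\zeta_-x_-^{N-1}\bigr).
\]
This expression is symmetric in $\theta$ and $\theta^{-1}$, so it defines a morphism $T\to V$. It vanishes at $t^0$. Fix $Q_0,\dots,Q_5$ and $e$ as in Proposition~\ref{prop:family}. The function $\Psi:=uG_0+vG_1+\delta Q(t)$ is regular also along $\delta=0$, because
\[
\Psi=uG_0+vG_1+z_+\alpha_+^{N-1}+z_-\alpha_-^{N-1}+\delta\Bigl(Q_0+\sum_{i=1}^5t_i^eQ_i\Bigr).
\]
It is $\iota$-invariant and has weight $(1-N,0)$. Let $\cA=\{\Psi=0\}$.

The weights of $a_+,\beta_+$ form a basis of $\mathbb Z^2$, and so do those of $a_-,\beta_-$. Hence $\cA\setminus\{u=v=0\}$ is a $\Gm^2$-torsor over a scheme $\widehat X$, which is covered by the charts $a_+=\beta_+=1$ and $a_-=\beta_-=1$. The morphism $(u:v)\colon\widehat X\to\pp^1$ is affine, so $\widehat X$ is quasi-projective. The involution $\iota$ acts freely on $\widehat X$, since $\theta\neq\pm1$. We define
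\[
X_0=\widehat X/\iota.
\]
Fix any value of $\theta$. Let $\tilde p\in\cA$ be the point with
\[
a_+=\beta_+=1,\qquad\alpha_-=\kappa,
\]
and all remaining coordinates equal to zero. Let $p\in X_0$ be its image.

Write $\widehat T$ for the open subset of $\A^5$ with coordinates $(\theta,\delta,\zeta_0,\zeta_1,y)$ given by $\theta\neq0,\pm1$ and $\delta\neq0$. Write $\widehat X^\circ$ for $\widehat X\cap\{\delta\neq0\}$.

\begin{lemma}\label{lem:structure}
The following statements hold:
\begin{enumerate}
\item $\widehat X^\circ$ is the complement of $\{ux_1=vx_0\}$ in $\cY\times_T\widehat T$;
\item $\cA$ is a normal variety, smooth along $\{\delta=0\}$, and the divisor of $\delta$ is the sum of the two prime divisors $\{a_\pm=0\}$; and
\item $X_0$ is birational to $\cY$ and is smooth at $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Over $\delta\neq0$, the quotient by the second factor of $\Gm^2$ has coordinates $u,v,x_0,\dots,x_N$ over $\widehat T$. They are subject to $ux_1-vx_0=\delta$ and $\Psi=0$. Given the first equation, the second is the equation of $Y_{Q(t)}$. A point of $\pp^1\times\pp^N$ with $ux_1\neq vx_0$ has representatives with $ux_1-vx_0=\delta$, and these form one orbit of the first factor. This proves (1).

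By Lemma~\ref{lem:boundary}, the morphism $\widehat X^\circ\to\widehat T$ is flat, with integral fibers and smooth generic fiber. As $\widehat X^\circ$ is a hypersurface, it is integral and normal. Along $\delta=0$, the equation $\Psi$ is affine linear in $z_\pm$, with coefficients $\alpha_\pm^{N-1}$. These have no common zero. So $\cA$ is smooth there, and each $\{a_\pm=0\}$ is an $\A^1$-bundle over a smooth irreducible variety. This proves (2). Statement (3) follows, because $\iota$ acts on $\cY\times_T\widehat T$ only through $\theta$.
\end{proof}

\subsection{The volume form}
We check that $p$ satisfies the hypothesis of Lemma~\ref{lem:model}.

\begin{proposition}\label{prop:form}
There is a toric form on $X_0$ that is regular and nonzero at $p$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:boundary}.(2), the map $(t,[x])$ identifies $X_0$ birationally with $T\times\pp^N$. Set
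\[
\mu=z_+z_-=\delta^{1-N}(\zeta_0^2+\tau\zeta_0\zeta_1+\zeta_1^2).
\]
The functions $\delta,\zeta_0,\zeta_1,\mu,1+\mu y$ generate $\cc(T)$. By Lemma~\ref{lem:boundary}.(1), the form
\begin{align*}
\omega&=\dlog\delta\wedge\dlog\zeta_0\wedge\dlog\zeta_1\wedge\dlog\mu\wedge\dlog(1+\mu y)\wedge\frac\Omega b\\
&=\pm\frac{d\tau\wedge d\delta\wedge d\zeta_0\wedge d\zeta_1\wedge dy}{\delta^N(1+\mu y)}\wedge\frac\Omega b
\end{align*}
is toric.

We compare it with a generator of the canonical bundle on the chart $a_+=\beta_+=1$ of $\widehat X$. There, $a_-=\delta$ and $\alpha_-=\kappa+\beta_-\alpha_+$. A generator near $\tilde p$ is
\[
\omega_0=\operatorname{Res}\frac{d\theta\wedge d\delta\wedge dz_+\wedge dz_-\wedge dy\wedge d\alpha_+\wedge d\beta_-\wedge dx_2\wedge\dots\wedge dx_N}{\Psi}.
\]
On this chart, we have
\[
\zeta_+=\delta^{N-1}z_+,\qquad\zeta_-=z_-,\qquad x_+=\alpha_+,\qquad x_-=\delta(\kappa+\beta_-\alpha_+).
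\]
The Jacobian of this change of variables is $\pm\delta^Nx_+$. Passing from $\theta,\zeta_\pm,x_\pm$ to $\tau,\zeta_0,\zeta_1,x_0,x_1$ only introduces powers of $\theta$ and $\kappa$. So, up to a unit,
\[
\omega_0=\frac{d\tau\wedge d\delta\wedge d\zeta_0\wedge d\zeta_1\wedge dy}{\delta^N}\wedge\operatorname{Res}\frac{dx_0\wedge\dots\wedge dx_N}{x_+\Psi}.
\]
The equations $u+\theta v=1$ and $ux_1-vx_0=\delta$ give $x_+u=x_0+\theta\delta$ and $x_+v=x_1-\delta$. Hence
\[
x_+\Psi=b+\delta R,\qquad R=\theta G_0-G_1+x_+Q(t).
\]
Here $b$ and $R$ are homogeneous in $x$, of degrees $N+1$ and $N$. Write $x=\rho\xi$, with $\xi$ in an affine chart of $\pp^N$. Then
\[
\operatorname{Res}\frac{dx_0\wedge\dots\wedge dx_N}{b+\delta R}
=\pm\operatorname{Res}\frac{d\rho\wedge\Omega(\xi)}{\rho\,b(\xi)+\delta R(\xi)}
=\pm\frac\Omega b.
\]
Thus $\omega$ is a unit multiple of $\omega_0/(1+\mu y)$. This finishes the proof, since $\mu(\tilde p)=0$ and $\widehat X\to X_0$ is \'etale.
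\end{proof}

\subsection{Linear systems that are free at the point}
The next proposition is the reason for taking the quotient by $\iota$.

\begin{proposition}\label{prop:weight}
Let $\cM$ be a mobile linear system on $X_0$ for which $p$ is not a base point. Let $mH+lF$ be the class of its strict transform on a general pencil $Y_{Q(t)}$. Then $l\geq m$.
\end{proposition}

\begin{proof}
The class has this form by the Lefschetz theorem. Let $D$ be the pull-back to $\widehat X$ of a general member of $\cM$. It is $\iota$-invariant, it has no component in $\{\delta=0\}$, and it does not contain the image of $\tilde p$.

The divisor $\{ux_1=vx_0\}$ has class $H+F$. So, on the generic fiber of $\widehat X^\circ\to\widehat T$, we have $D\sim(l-m)F$. All fibers are integral and $\widehat T$ is factorial, so all vertical divisors are principal. Thus $D\sim(l-m)F$ on $\widehat X^\circ$. In other words, $D$ is defined there by a regular function $f$ of weight $(l-m,0)$ on $\cA\cap\{\delta\neq0\}$.

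The function $f\cdot\iota^*f$ is $\iota$-invariant. So it has the same order, say $k$, along $\{a_+=0\}$ and $\{a_-=0\}$. By Lemma~\ref{lem:structure}.(2), the function
\[
h=\delta^{-k}f\cdot\iota^*f
\]
is regular on all of $\cA$. It has weight $(2(l-m),0)$ and it defines $2D$ on $\widehat X$. In particular, $h(\tilde p)\neq0$.

The diagonal subgroup $\Gm\subset\Gm^2$ acts on $a_+,\beta_+,\alpha_-$ with weights $1,0,0$. So the orbit $\lambda\cdot\tilde p$ has a limit in $\cA$ as $\lambda\to0$. Along this orbit, $h$ equals $\lambda^{2(l-m)}h(\tilde p)$. We conclude that $l\geq m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:main}]
Set $N=n-5\geq100$, so that $\dim X_0=n$. By Proposition~\ref{prop:form} and Lemma~\ref{lem:model}, a neighborhood of $p$ is isomorphic to an open subset of $X\setminus B$, for a $\qq$-factorial dlt pair $(X,B)$ of cluster type.

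Suppose that a birational map $\varphi\colon X\dashrightarrow\pp^n$ is defined at $p$. Let $\cM$ be the strict transform of the system of hyperplanes, and let $mH+lF$ be its class on a general pencil. We have $m\geq1$, since $\varphi$ does not contract the fibers of $\cY\to T\times\pp^1$. By Proposition~\ref{prop:weight}, we have $l\geq m$. By Proposition~\ref{prop:family}, $K+\frac1m\cM$ is pseudo-effective. But on the model $\pp^n$, this class has degree $-(n+1)+\frac1m<0$. This contradiction proves the theorem.

For the corollary, let $U$ be the smooth locus of $X\setminus B$.
\end{proof}

\section{Examples and questions}

The two examples in this section prove Theorem~\ref{thm:unbounded}. They do not depend on the previous sections.

\begin{example}\label{ex:affine}
We construct a sequence that is not affinely bounded. Let $n\geq4$, let $G$ be a general form of degree $n$ on $\pp^n$, and consider the pencil
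\[
ux_1\cdots x_n+vG(x_0,\dots,x_n)=0.
\]
Choose $k$ smooth members $F_1,\dots,F_k$. Let $\sigma(u,v)$ be the form of degree $k$ that vanishes at the corresponding points. Define
\[
X_k=\{ux_1\cdots x_n+vG(\sigma x_0',x_1,\dots,x_n)=0\},\qquad B_k=\{vx_0'=0\},
\]
in the $\pp^n$-bundle over $\pp^1$ on which $x'_0$ has bidegree $(-k,1)$ and the other $x_i$ have bidegree $(0,1)$.

All fibers of $X_k\to\pp^1$ are reduced and the general one is smooth, so $X_k$ is normal. By adjunction, $K_{X_k}+B_k\sim0$. Setting $x_0=\sigma x'_0$ identifies $X_k$ birationally with $\pp^n$. On the chart $u=x_0=1$, the volume form of the pair is
\[
\operatorname{Res}\frac{dv\wedge dx_1\wedge\dots\wedge dx_n}{v(x_1\cdots x_n+vG)}=\pm\dlog x_1\wedge\dots\wedge\dlog x_n.
\]
Hence $(X_k,B_k)$ is log Calabi--Yau, of index one and birational complexity zero.

The $F_i$ are birationally superrigid~\cite{dF13}, so they are not ruled. They define divisorial valuations over $X_k$. These are not divisors of $X_k$, because the fibers over $\{\sigma=0\}$ are cones. By Abhyankar's lemma~\cite[VI.1.2]{Kol96}, a divisorial valuation that is not ruled is a divisor on every smooth projective model. So, for any dense open $U\subset X_k$, every smooth projective compactification of $U^{\rm reg}$ has at least $k$ boundary divisors. In a family of finite type, such compactifications can be chosen with a bounded number of boundary divisors. Thus $\{X_k\}_{k\geq1}$ is not affinely bounded.
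\end{example}

\begin{example}\label{ex:cluster}
We construct Fano threefolds of large cluster type. Let $p_1,\dots,p_k\in\mathbb Z^2$ be the vertices of a convex polygon that contains the origin in its interior. Let $X$ be the toric Fano threefold given by the face fan of the pyramid with vertices $(p_i,1)$ and $(0,0,-1)$. Let $D_1,\dots,D_k,D_\infty$ be its invariant divisors, and let $\chi_1,\chi_2,\chi$ be the coordinate characters. The toric form
\[
\dlog\chi_1\wedge\dlog\chi_2\wedge\dlog(\chi-1)
\]
has divisor $-B$, where $B=D_\infty+\overline{\{\chi=1\}}$. For each $i$, the union of the open orbit of $X$ and the open orbit of $D_i$ is $\Gm^2\times\A^1_\chi$. Removing $\{\chi=1\}$ from it leaves a torus. So $(X,B)$ is of cluster type and $\mathcal C(X,B)\leq k$.

Conversely, let $U\subset X\setminus B$ be isomorphic to a big open subset of a torus. The unit $\chi-1$ is a multiple of a character of that torus. This character is primitive, since the general fiber of $\chi$ is irreducible. So $U\cap\{\chi=0\}$ is irreducible, and $U$ meets at most one $D_i$. Hence $\mathcal C(X,B)=k$. The same argument applies to the product of $(X,B)$ with $(\pp^{n-3},\Sigma^{n-3})$.
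\end{example}

For $k>3$, the threefolds of Example~\ref{ex:cluster} are not $\qq$-factorial.

\begin{question}
Let $(X,B)$ be a cluster type pair, where $X$ is a $\qq$-factorial Fano variety of dimension $n\geq2$. Is $\mathcal C(X,B)\leq n$?
\end{question}

Smooth rational surfaces are uniformly rational, so Theorem~\ref{thm:main} has no analog in dimension two. Our proof needs large dimension for the estimates of Section 3.

\begin{question}
Does Theorem~\ref{thm:main} hold in dimension three? Can one take $X\setminus B$ to be smooth and affine?
\end{question}

\end{document}
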